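# A COMPLETE BOUNDED EMBEDDING OF TEICHMÜLLER SPACE IN HILBERT SPACE

Claude

*Autonomous unpublished manuscript*

**Abstract.** P. Yang asked for complete complex submanifolds of $\mathbb C^N$ with bounded image, and N. Mok asked whether the bidisc carries a complete Kähler metric with holomorphic bisectional curvature at most $-1$. Both questions now have positive answers. We consider them for Teichmüller spaces. We show that every Teichmüller space $T_{g,n}$ has a complete holomorphic embedding into Hilbert space with bounded image. It follows that $T_{g,n}$ carries a complete Kähler metric with bisectional curvature at most $-1$. The proof rests on a count of short geodesics in quasi-Fuchsian manifolds that is uniform over a Bers slice.

## 1. Introduction and the main result

Write $\Delta$ for the open unit disc and $\ell^2$ for the separable complex Hilbert space. Let $T_{g,n}$ be the Teichmüller space of surfaces of genus $g$ with $n$ punctures. We always assume that $2g-2+n>0$ and $3g-3+n\ge1$.

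Yang's question [Y] on complete bounded complex submanifolds was first answered by P. Jones [J], who found a complete bounded holomorphic immersion $\Delta\to\mathbb C^2$. J. Globevnik [G] found complete closed hypersurfaces in balls. B. Drinovec Drnovšek [D] embedded every strictly pseudoconvex domain completely and properly into a ball of high dimension.

Recently K. Broder and H. Gaussier [BG] observed that a complete bounded immersion yields a complete Kähler metric with bisectional curvature at most $-1$. In this way they solved Mok's problem for polydiscs. They also treated analytic polyhedra, strictly pseudoconvex domains, pseudoconvex domains in $\mathbb C^2$ with real analytic boundary, and products of these.

We are interested in Teichmüller space, on which negatively curved Kähler metrics have long been studied. The Weil–Petersson metric has negative bisectional curvature but is not complete [W1, W2]. C. McMullen [M] constructed a complete Kähler hyperbolic metric. K. Liu, X. Sun and S.-T. Yau [LSY] constructed a complete Kähler metric whose holomorphic sectional and Ricci curvatures are pinched between negative constants. These results do not give a complete metric with a negative upper bound for the bisectional curvature. In genus zero such a metric can be obtained from [BG], see Section 11. For $g\ge3$ we know of no earlier answer.

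**DEFINITION 1.1.** *A holomorphic map $F$ from a complex manifold $M$ to $\ell^2$ is complete if every path $[0,1)\to M$ whose image under $F$ has finite length stays in a compact subset of $M$.*

For an immersion this says that the induced metric is complete. We prove the following.

**THEOREM 1.1.** *There is a complete holomorphic embedding $F\colon T_{g,n}\to\ell^2$ with bounded image. It can be chosen so that finitely many of its coordinates already form an embedding.*

This settles the analogue of Mok's problem for all Teichmüller spaces.

**COROLLARY 1.2.** *$T_{g,n}$ carries a complete Kähler metric whose holomorphic bisectional curvature is everywhere at most $-1$.*

**Proof.** We argue as in [BG]. Rescale so that $|F|\le1/2$, and consider the Kähler metric with potential $-\log(1-|F|^2)$. It dominates the metric with potential $|F|^2$, so it is complete.

Let $F^m$ consist of the first $m$ coordinates of $F$. For large $m$ this is an immersion into the unit ball of $\mathbb C^m$. On that ball the metric with potential $-\log(1-|z|^2)$ satisfies
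$$R(v,\bar v,w,\bar w)=-|v|^2|w|^2-|\langle v,w\rangle|^2 .$$
Bisectional curvature does not increase on passing to a complex submanifold. Hence the metric with potential $-\log(1-|F^m|^2)$ has bisectional curvature at most $-1$. Since $F^m\to F$ uniformly on compact sets, these potentials converge locally with all derivatives, and the bound passes to the limit. ∎

**Remark.** The conclusions of Theorem 1.1 and Corollary 1.2 pass to finite products of Teichmüller spaces and to closed complex submanifolds of such products. We do not obtain an embedding into a space of finite dimension, and our metric is not invariant under the mapping class group.

## 2. Outline of the proof of Theorem 1.1

The punctured case will be reduced to the closed one at the end. So let $S$ be a closed oriented surface of genus $g\ge2$, let $T$ be its Teichmüller space and let $\mathrm{Mod}$ be its mapping class group. By a *curve* we mean an isotopy class of essential simple closed curves on $S$. We write $\ell_Y(\gamma)$ for the hyperbolic length of $\gamma$ on $Y\in T$.

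The *pants graph* has the pants decompositions of $S$ as vertices and the elementary moves as edges. It is connected [HT], and it has finitely many vertices and edges modulo $\mathrm{Mod}$. Let $d_{\mathcal P}$ be its distance. Fix a vertex $P_0$ and put
$$|P|=d_{\mathcal P}(P_0,P),\qquad k(\gamma)=\min\{|P|:\gamma\in P\}.$$

Fix also a marked Riemann surface $X$, homeomorphic to $S$ with the opposite orientation. We use the following results of L. Bers [B1, B2].

- The space $T$ is contractible, and there is a biholomorphic map $\beta$ of $T$ onto a bounded domain in $\mathbb C^{3g-3}$.
- For each $Y\in T$ there is a marked quasi-Fuchsian manifold $N_Y=\mathbb H^3/\Gamma_Y\cong S\times\mathbb R$ whose two ends are bounded by $X$ and $Y$. Its holonomy depends holomorphically on $Y$.
- If $\lambda_\gamma(Y)$ is the length of the closed geodesic $\gamma^*$ of $N_Y$ in the class $\gamma$, then
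$$\lambda_\gamma(Y)\le2\,\ell_Y(\gamma).\tag{2.1}$$

Taking a logarithm of the multiplier of $\gamma$, we get a holomorphic function $L_\gamma$ on $T$ with $\operatorname{Re}L_\gamma=\lambda_\gamma>0$. The convex core of $N_Y$ is compact and contains all closed geodesics. Only finitely many of them have length below a given bound.

Most of the paper is devoted to the following count.

**THEOREM 2.1.** *There is a constant $C_0$ such that for all $Y\in T$, $K\ge1$ and $j\ge0$,*
$$\#\{\gamma:\ k(\gamma)\le j,\ \lambda_\gamma(Y)\le K\}\le e^{C_0K}(1+j).$$

The point is that the bound is linear in $j$ and does not depend on $Y$. We shall use it in this form.

**COROLLARY 2.2.** *Let $s=C_0+1$. The map*
$$\Phi(Y)=\Bigl(\frac{e^{-sL_\gamma(Y)}}{1+k(\gamma)}\Bigr)_\gamma$$
*is a bounded holomorphic map from $T$ to $\ell^2$.*

Suppose that a path in $T$ produces short pants decompositions arbitrarily far from $P_0$. We shall cut it into consecutive pieces such that, on the $m$-th piece, some curve with $k(\gamma)=O(m)$ turns from long to short. This piece contributes at least $c/m$ to the length of the image under $\Phi$. So the map is bounded because $\sum m^{-2}$ converges, while the path is long because $\sum m^{-1}$ diverges. The use of such steps to obtain completeness is familiar from Yang's problem, see [J] and [G, Section 11]. The remaining divergent paths are handled by adding coordinates made from Jones's immersion.

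From now on $C$ and $c$ denote positive constants that depend only on $g$, $X$ and $P_0$. They may change from line to line.

## 3. Beginning of the proof of Theorem 2.1

We first describe the idea. Through each $\gamma^*$ we pass a surface. The volume of the part of the convex core between this surface and the end $X$ is $O(1+k(\gamma))$, so few short geodesics lie in that part. Of two curves that cross, one must lie in the part belonging to the other, or meet its surface. Since at most $3g-3$ curves can be disjoint, the total number is small.

The volume estimate is a version of J. Brock's upper bound for the volume of the convex core [Br]. Ordering curves by their height in $S\times\mathbb R$ is a basic tool of [BCM]. We prove what we need of both.

Let $N\cong S\times\mathbb R$ be a marked quasi-Fuchsian manifold. For $N=N_Y$ we let the upper end be the one bounded by $X$. Call a map $f\colon S\to N$ *admissible* if it is homotopic to $u\mapsto(u,0)$.

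Let $z$ be a 2-cycle mod 2 in $N$ and let $y$ be a point outside its support. Let $\sigma_z(y)\in\mathbb Z/2$ be the intersection number of $z$ with a ray from $y$ to the upper end. It does not depend on the ray, because every loop can be pushed upwards off $z$. It is locally constant in $y$, additive in $z$, and unchanged by a homotopy of $z$ that misses $y$.

For an admissible map $f$ and $y\notin f(S)$ we say that $y$ is *above* $f$ if $\sigma_f(y)=0$, and *below* $f$ otherwise. For admissible Lipschitz maps $f,f'$ put
$$E(f,f')=\{y\notin f(S)\cup f'(S):\ \sigma_f(y)\ne\sigma_{f'}(y)\},\qquad V(f,f')=\operatorname{vol}E(f,f').$$
The images of such maps have volume zero, so $V$ satisfies the triangle inequality. The set $E(f,f')$ is contained in the image of every homotopy from $f$ to $f'$.

**LEMMA 3.1.** *For each $Y\in T$ there is an admissible map $f_0\colon S\to N_Y$, which is $4$-Lipschitz for the hyperbolic metric of $X$, such that each point of the convex core lies on $f_0(S)$ or below $f_0$.*

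**Proof.** Let $\Omega$ be the component of the domain of discontinuity that covers $X$. The nearest point retraction from $\Omega$ to the convex hull of the limit set is equivariant. It is $4$-Lipschitz for the Poincaré metric of $\Omega$ by a theorem of Epstein and Marden [EM]. Let $f_0$ be the induced map. Each point of $\Omega$ is joined to its image by a geodesic ray that meets the convex hull only at that image. Along these rays $f_0$ can be pushed arbitrarily far into the upper end without crossing the rest of the core. ∎

## 4. The volume between two straight surfaces

By a *triangulation* of $S$ we mean a finite decomposition into triangles, in which the vertices of a triangle may coincide. Let $\tau$ be a triangulation. Place the vertices of its lift to $\widetilde S$ equivariantly in $\mathbb H^3$. Extend over each triangle by interpolating linearly in the hyperboloid model and projecting back to the hyperboloid. This induces an admissible map $S\to N$, which we call a *straight map* for $\tau$. Each lifted triangle is mapped onto the convex hull of the images of its vertices.

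Define
$$V(\tau,\tau')=\sup V(f,f'),$$
where the supremum is taken over all marked quasi-Fuchsian manifolds and all straight maps $f$ for $\tau$ and $f'$ for $\tau'$. This quantity depends only on the isotopy classes of $\tau$ and $\tau'$, and it satisfies the triangle inequality. Moreover $V(\varphi\tau,\varphi\tau')=V(\tau,\tau')$ for $\varphi\in\mathrm{Mod}$, since $\varphi$ only changes the marking.

Recall that all tetrahedra in $\mathbb H^3$ have volume less than $2$. The convex hull of six points is a union of at most $15$ tetrahedra, so its volume is less than $30$.

**LEMMA 4.1.** *(a) $V(\tau,\tau')<\infty$ for all $\tau,\tau'$.*

*(b) Let $A$ be an essential annulus that is a union of $m$ triangles of $\tau$, and let $\theta$ be a Dehn twist supported in $A$. Then for all $q\in\mathbb Z$,*
$$V(\tau,\theta^q\tau)\le 60m+2V(\tau,\tau).$$

**Proof.** (a) Join the lifts $\tilde f$ and $\tilde f'$ by the geodesic homotopy. Over the intersection of a lifted triangle of $\tau$ with a lifted triangle of $\tau'$, this homotopy stays in the convex hull of six points. Modulo deck transformations there are finitely many such intersections, and their number depends only on $\tau$ and $\tau'$.

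(b) By the triangle inequality and invariance, it is enough to prove $V(f,f')\le60m$ for one pair of straight maps in each manifold $N$. Choose them so that they agree outside the interior of $A$. Then the cycle $f+f'$ equals, mod 2, the torus $z$ made from $f|A$ and $f'|A$.

Let $a$ be the deck transformation generating the stabilizer of a lift $\widetilde A$, and let $\pi$ be the nearest point projection of $\mathbb H^3$ to the axis of $a$. On $\widetilde A$, deform $\tilde f$ to $\pi\circ\tilde f$ and $\tilde f'$ to $\pi\circ\tilde f'$ along geodesics. The two homotopies commute with $a$ and agree on the boundary of $\widetilde A$. So they deform $z$ to a cycle that factors through a circle, and such a cycle bounds within the closed geodesic.

The preimage of an interval under $\pi$ is convex. Therefore the track of each of the $2m$ triangles lies in the convex hull of its three vertices and their three projections. Off these $2m$ sets and the closed geodesic we have $\sigma_z=0$. Hence $V(f,f')\le60m$. ∎

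Choose a representative $P^i$ of each $\mathrm{Mod}$-orbit of pants decompositions. Choose a triangulation $\tau^i$ in which disjoint annuli around the curves of $P^i$ are unions of triangles. For $\varphi\in\mathrm{Mod}$ we say that $\varphi\tau^i$ is *adapted* to $\varphi P^i$.

**LEMMA 4.2.** *If $\tau$ and $\tau'$ are adapted to $P$ and $P'$, then $V(\tau,\tau')\le C(1+d_{\mathcal P}(P,P'))$.*

**Proof.** Suppose first that $P=P'$. By invariance we may assume that $\tau=\tau^i$ and $\tau'=\varphi\tau^i$, where $\varphi$ stabilizes $P^i$. The twists about the curves of $P^i$ generate a subgroup of finite index in this stabilizer. So $\varphi=\theta\psi$, where $\theta$ is a product of powers of these twists and $\psi$ belongs to a fixed finite set. Then
$$V(\tau,\tau')\le V(\tau,\theta\tau)+V(\tau,\psi\tau).$$
The first term is bounded by applying Lemma 4.1(b) to each annulus in turn. The second is bounded by Lemma 4.1(a).

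The pants graph has finitely many edges modulo $\mathrm{Mod}$. So by Lemma 4.1(a), adjacent pants decompositions have some adapted triangulations with $V\le C$. By the first part this holds for all their adapted triangulations. Summing along a shortest path from $P$ to $P'$ proves the lemma. ∎

## 5. A surface through a given closed geodesic

Fix $Y\in T$ and write $N=N_Y$ and $\lambda_\gamma=\lambda_\gamma(Y)$. For $y\in N$ let $r(y)$ be the length of the shortest noncontractible loop at $y$. The surfaces in the next lemma are the simplicial hyperbolic surfaces of F. Bonahon [Bo].

**LEMMA 5.1.** *For every curve $\gamma$ there is an admissible Lipschitz map $f_\gamma\colon S\to N$ such that*

*(i) $f_\gamma$ maps a simple closed curve in the class $\gamma$ once around $\gamma^*$;*

*(ii) $V(f_0,f_\gamma)\le C(1+k(\gamma))$;*

*(iii) for $0<\varepsilon\le1$, the set $\{y\in f_\gamma(S):r(y)\ge\varepsilon\}$ is covered by at most $C\varepsilon^{-2}$ balls of radius $1$.*

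**Proof.** Choose $P\ni\gamma$ with $|P|=k(\gamma)$, and a triangulation $\tau_P$ adapted to $P$. There are finitely many pairs $(P,\gamma)$ modulo $\mathrm{Mod}$. So by Lemmas 4.1(a) and 4.2 there is a triangulation $\tau$ with one vertex, having $\gamma$ as an edge, such that $V(\tau_P,\tau)\le C$.

Let $a$ be the deck transformation that corresponds to this edge. Let $f_\gamma$ be the straight map for $\tau$ which sends the corresponding lift of the vertex to a point $x$ on the axis of $a$. Then (i) holds.

To prove (ii), fix a triangulation $\tau_0$ adapted to $P_0$. Let $f$ be the straight map for $\tau_0$ whose lift agrees with $\tilde f_0$ at the vertices. Since $f_0$ is $4$-Lipschitz, the geodesic homotopy from $f_0$ to $f$ lies in a bounded number of balls of bounded radius. So $V(f_0,f)\le C$. Lemma 4.2 gives $V(f,f_\gamma)\le C(1+k(\gamma))$, and (ii) follows.

For (iii) we take $x$ so close to an endpoint $\xi$ of the axis that no triangle is mapped to a segment. To see that this is possible, consider a triangle with vertices $x,bx,b'x$.

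- If $\xi,b\xi,b'\xi$ are distinct, the triangle is nondegenerate for $x$ near $\xi$.
- Otherwise two of its vertices are distinct points of one translate of the axis. The third lies on a different translate, because the three sides are essential simple loops and so cannot all belong to one cyclic group. Two different translates meet in at most one point, so the triangle is degenerate for at most one $x$.

Give $S$ the metric induced by $f_\gamma$. It is made of $4g-2$ hyperbolic triangles, so its area is at most $\pi(4g-2)$. The edge $\gamma$ passes straight through the image of the vertex. Hence the angles on each side of it add up to at least $\pi$, and the cone angle is at least $2\pi$. So $S$ is nonpositively curved, and a disc of radius $\rho$ in its universal cover has area at least $\pi\rho^2$.

The map $f_\gamma$ does not increase lengths and is injective on $\pi_1$. So if $r(f_\gamma(u))\ge\varepsilon$, the disc of radius $\varepsilon/3$ around $u$ is embedded, and its area is at least $\pi\varepsilon^2/9$. A maximal $(2\varepsilon/3)$-separated set of such points $u$ therefore has at most $C\varepsilon^{-2}$ elements. The unit balls around their images give (iii). ∎

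## 6. Short geodesics above a surface

Comparing volumes of balls in $\mathbb H^3$, we see that the number of homotopy classes of loops at $y$ of length at most $R$ is at most
$$Ce^{2R}\min(r(y),1)^{-3}.\tag{6.1}$$
This has the following consequence:
$$\text{if }r(y')\ge\varepsilon,\ \ 0<\varepsilon\le1,\ \ \operatorname{dist}(y,y')\le\rho,\quad\text{then}\quad r(y)\ge c\,\varepsilon^3e^{-4\rho}.\tag{6.2}$$
Indeed, take the powers with exponents between $0$ and $1/r(y)$ of a shortest loop at $y$. They give distinct classes at $y'$, of length at most $2\rho+1$.

Let $\mu\le1$ be a Margulis constant. The components of $\{r<\mu\}$ are solid tori, one around each primitive closed geodesic of length less than $\mu$. By (6.2) there is a universal constant $\varepsilon_0\in(0,\mu)$ such that $r<\mu$ at all points within distance $2$ of $\{r\le\varepsilon_0\}$.

Call a curve $\delta$ *thin* if $\lambda_\delta<\varepsilon_0$. For thin $\delta$ let $W_\delta$ be the component of $\{r\le\varepsilon_0\}$ that contains $\delta^*$. For other $\delta$ let $W_\delta=\delta^*$. Let $U_\delta$ be the closed $1$-neighbourhood of $W_\delta$. It is connected.

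In both cases $W_\delta$ contains a point with $r\ge\varepsilon_0$. For thin $\delta$, take a boundary point. Otherwise, a geodesic $\delta^*$ contained in $\{r<\varepsilon_0\}$ would be the core of a Margulis tube, and then $\delta$ would be thin. In particular
$$\operatorname{vol}U_\delta\ge c.\tag{6.3}$$

Fix $K\ge1$ and let $\mathcal S_K=\{\delta:\lambda_\delta\le K\}$.

**LEMMA 6.1.** *(a) Each ball of radius $1$ in $N$ meets $U_\delta$ for at most $e^{CK}$ curves $\delta\in\mathcal S_K$.*

*(b) If $f=f_0$ or $f=f_\gamma$, then $f(S)$ meets $U_\delta$ for at most $e^{CK}$ curves $\delta\in\mathcal S_K$.*

**Proof.** (a) Let $y$ be the centre of the ball. If the ball meets $U_\delta$ and $\delta$ is thin, then $y$ lies in the $\mu$-tube of $\delta$. So this happens for at most one thin curve.

If $\delta$ is not thin, then $y$ is within distance $K+2$ of a point with $r\ge\varepsilon_0$, so $r(y)\ge ce^{-4K}$ by (6.2). Also $\delta$ is represented by a loop at $y$ of length at most $K+4$. Now apply (6.1).

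(b) The set $f_0(S)$ is covered by a bounded number of unit balls, so (a) applies to it.

Let $f=f_\gamma$ and suppose that $f(S)$ meets $U_\delta$. We claim that the intersection contains a point with $r\ge ce^{-4K}$. If $\delta$ is not thin, every point of $U_\delta$ has this property, by (6.2). If $\delta$ is thin, then $U_\delta$ lies in a solid torus and cannot contain $f(S)$. So $f(S)$ meets the boundary of $U_\delta$, which is within distance $1$ of $\{r=\varepsilon_0\}$, and (6.2) applies again. The claim, Lemma 5.1(iii) and part (a) give (b). ∎

For a curve $\gamma$ let $\mathcal A(\gamma)$ be the set of all $\delta\in\mathcal S_K$ such that $\delta^*$ meets $f_\gamma(S)$ or lies above $f_\gamma$.

**PROPOSITION 6.2.** $\ \#\mathcal A(\gamma)\le e^{CK}(1+k(\gamma))$.

**Proof.** By Lemma 6.1(b) we need only count those $\delta\in\mathcal A(\gamma)$ for which $U_\delta$ misses both $f_0(S)$ and $f_\gamma(S)$. For such $\delta$ the geodesic $\delta^*$ is above $f_\gamma$. By Lemma 3.1 it is below $f_0$. Since $U_\delta$ is connected, $U_\delta\subset E(f_0,f_\gamma)$.

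By Lemma 6.1(a), no point belongs to more than $e^{CK}$ of these sets. So by (6.3) their number is at most $Ce^{CK}V(f_0,f_\gamma)$. Lemma 5.1(ii) finishes the proof. ∎

## 7. Two crossing curves

The surfaces $f_\gamma$ need not be embedded and the geodesics may be knotted. For this reason we prove the next lemma by a parity argument.

**LEMMA 7.1.** *If $\gamma,\delta\in\mathcal S_K$ have nonzero geometric intersection number, then $\delta\in\mathcal A(\gamma)$ or $\gamma\in\mathcal A(\delta)$.*

**Proof.** We may assume that $\delta^*$ misses $f_\gamma(S)$ and that $\gamma^*$ misses $f_\delta(S)$. In particular the two geodesics are disjoint. After composing $f_\gamma$ and $f_\delta$ with isotopies of $S$, we may assume that the simple closed curves in Lemma 5.1(i) are geodesics of $X$.

Write $N=S\times\mathbb R$, and choose $t_0$ so that both surfaces lie in $S\times(-\infty,t_0-1)$. Let $G,G'\colon S\times[0,1]\to N$ be homotopies from $f_\gamma$ and $f_\delta$ to $u\mapsto(u,t_0)$. We take them vertical near time $1$, and lower than $t_0$ before time $1$. A point of $\delta^*$ is below the level $t_0$. So it is above $f_\gamma$ exactly when the mod 2 degree of $G$ at this point is $1$. The same holds for $\gamma^*$, $f_\delta$ and $G'$.

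Lift the homotopies to maps $\widetilde G,\widetilde G'\colon\widetilde S\times[0,1]\to\widetilde S\times\mathbb R$ that end at $u\mapsto(u,t_0)$. By compactness,
$$\text{the first coordinates of }\widetilde G(u,t)\text{ and }\widetilde G'(u,t)\text{ are at bounded distance from }u.\tag{7.1}$$
Choose geodesic lines $l,l'\subset\widetilde S$ that cover $\gamma,\delta$ and cross each other. Consider the strips
$$\Sigma=\widetilde G|\,l\times[0,1],\qquad \Sigma'=\widetilde G'|\,l'\times[0,1].$$
Their edges at time $0$ are lifts $\tilde\gamma$ and $\tilde\delta$ of $\gamma^*$ and $\delta^*$.

The lines $l$ and $l'$ diverge from each other. So by (7.1), the set of pairs of points at which $\Sigma$ and $\Sigma'$ take the same value is compact. After a small perturbation into general position, it is a compact 1-manifold. It has exactly one endpoint at height $t_0$, lying over $l\cap l'$. Its other endpoints are the intersections of $\tilde\delta$ with $\Sigma$ and of $\tilde\gamma$ with $\Sigma'$. The total number of endpoints is even, so one of these two intersection numbers is odd. By symmetry, assume that it is the intersection number of $\tilde\delta$ with $\Sigma$.

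Let $H$ be a half-plane of $\widetilde S$ bounded by $l$. The map $\widetilde G|H\times[0,1]$ is proper. Its boundary consists of $\Sigma$, a part of the lift of $f_\gamma$, and a part of the level $t_0$. The line $\tilde\delta$ misses the last two. Hence the mod 2 degree of this map is different at the two ends of $\tilde\delta$.

One end of $l'$ goes far into $H$, and the other goes far into its complement. By (7.1), the points of $\tilde\delta$ near the second end have no preimages in $H\times[0,1]$, so the degree there is $0$. So the degree near the first end is $1$. Again by (7.1), all preimages under $\widetilde G$ of points near that end lie in $H\times[0,1]$. Therefore the full mod 2 degree of $\widetilde G$ there is $1$, and so is the degree of $G$ along $\delta^*$. Thus $\delta^*$ is above $f_\gamma$. ∎

## 8. Completion of the proof of Theorem 2.1 and the proof of Corollary 2.2

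Form a graph whose vertices are the curves $\gamma\in\mathcal S_K$ with $k(\gamma)\le j$. Join two vertices when the curves have nonzero intersection number. Let $v$ be the number of vertices, which is finite.

By Proposition 6.2, $\#\mathcal A(\gamma)\le M:=e^{CK}(1+j)$ for each vertex $\gamma$. By Lemma 7.1 the graph has at most $Mv$ edges. By Turán's theorem it has at least $v/(2M+1)$ pairwise nonadjacent vertices. These are disjoint curves, so there are at most $3g-3$ of them. Hence
$$v\le(3g-3)(2M+1).$$
No constant in the argument depends on $Y$. Theorem 2.1 is proved. ∎

**Proof of Corollary 2.2.** For integers $K\ge1$ and $i\ge0$, consider the curves with
$$K-1<\lambda_\gamma(Y)\le K,\qquad 2^i\le1+k(\gamma)<2^{i+1}.$$
By Theorem 2.1 there are at most $e^{C_0K}2^{i+1}$ of them. So
$$|\Phi(Y)|^2\le\sum_{K\ge1}\sum_{i\ge0}e^{C_0K}\,2^{i+1}\,e^{-2s(K-1)}\,4^{-i}.$$
The right side is finite and does not depend on $Y$. A bounded map to $\ell^2$ with holomorphic coordinates is holomorphic. ∎

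## 9. Short pants decompositions

Say that a pants decomposition $P$ is *$K$-short at $Y$* if $\lambda_\gamma(Y)\le K$ for all $\gamma\in P$. By a theorem of Bers there is a constant $B$ such that every hyperbolic metric on $S$ has a pants decomposition with all lengths at most $B/2$ [Bu]. We call it a *Bers decomposition*. By (2.1), a Bers decomposition of $Y$ is $B$-short at $Y$. So we may define
$$h(Y)=\max\{|P|:\ P\text{ is }B\text{-short at }Y\}.$$

**LEMMA 9.1.** *(a) The sets $\{h\ge m\}$ are closed in $T$.*

*(b) For every $K$ there is a constant $D(K)\ge1$, independent of $Y$, such that $|P|\le h(Y)+D(K)$ whenever $P$ is $K$-short at $Y$.*

**Proof.** (a) The functions $\lambda_\gamma$ are positive and pluriharmonic. By Harnack's inequality, on a compact subset of $T$ they are comparable to their values at a fixed point, uniformly in $\gamma$. So only finitely many $P$ are $B$-short somewhere on a given compact set. Thus $\{h\ge m\}$ is a locally finite union of closed sets.

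(b) We use Thurston's theorem on the existence of pleated surfaces [CEG]. It gives a hyperbolic metric $Z$ on $S$ and an admissible $1$-Lipschitz map $Z\to N_Y$ such that $\ell_Z(\gamma)=\lambda_\gamma(Y)$ for all $\gamma\in P$.

A Bers decomposition $P'$ of $Z$ is $B$-short at $Y$, so $|P'|\le h(Y)$. By the collar lemma on $Z$, the intersection number of $P$ and $P'$ is bounded in terms of $K$. Modulo $\mathrm{Mod}$ there are finitely many such pairs, so $d_{\mathcal P}(P,P')\le D(K)$. ∎

**PROPOSITION 9.2.** *Let $Y_t$, $0\le t<1$, be a path in $T$ on which $h$ is unbounded. Then its image under $\Phi$ has infinite length.*

**Proof.** Put $D=D(2B)$, and choose $m_0$ with $2Dm_0>h(Y_0)$. For $m\ge m_0$ let $t_m$ be the first time at which $h(Y_t)\ge2Dm$. It exists and is positive by Lemma 9.1(a), and $t_{m}\le t_{m+1}$.

A decomposition that is $B$-short at time $t_m$ is $2B$-short at some earlier time, when $h<2Dm$. So Lemma 9.1(b) gives
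$$2Dm\le h(Y_{t_m})<2Dm+D.\tag{9.1}$$

Let $m>m_0$. Choose $P$ that is $B$-short at time $t_m$ and satisfies $|P|=h(Y_{t_m})$. If $P$ were $2B$-short at time $t_{m-1}$, then Lemma 9.1(b) and (9.1) would give
$$|P|\le h(Y_{t_{m-1}})+D<2Dm,$$
which is false. So there is a curve $\gamma\in P$ with
$$\lambda_\gamma(Y_{t_{m-1}})>2B,\qquad \lambda_\gamma(Y_{t_m})\le B,\qquad k(\gamma)\le|P|<2Dm+D.$$
Looking only at the coordinate of $\Phi$ that belongs to $\gamma$, we obtain
$$|\Phi(Y_{t_m})-\Phi(Y_{t_{m-1}})|\ge\frac{e^{-sB}-e^{-2sB}}{1+2Dm+D}.$$
The sum of the right sides over $m$ diverges. ∎

## 10. Proof of Theorem 1.1

We begin with a closed surface. Let $J\colon\Delta\to\mathbb C^2$ be a complete bounded holomorphic immersion [J]. Enumerate the curves as $\alpha_1,\alpha_2,\dots$ and put
$$\Psi=\bigl(2^{-i}J(e^{-L_{\alpha_i}})\bigr)_{i\ge1},\qquad F=(\beta,\Phi,\Psi).$$
By Corollary 2.2, $F$ is a bounded holomorphic map into a separable Hilbert space. It is an embedding because $\beta$ is one.

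Let $Y_t$, $0\le t<1$, be a path whose image under $F$ has finite length. We show in three steps that it stays in a compact set.

*Step 1. For every $K$, only finitely many pants decompositions are $K$-short at some point of the path.*

By Proposition 9.2, $h$ is bounded on the path, say by $h_0$. Suppose that $P$ is $K$-short at $Y_t$ and that $\gamma\in P$. Then $k(\gamma)\le h_0+D(K)$ by Lemma 9.1(b). So the $\gamma$-coordinate of $\Phi(Y_t)$ has modulus at least
$$\frac{e^{-sK}}{1+h_0+D(K)}.$$
A path of finite length in $\ell^2$ is relatively compact. Hence only finitely many coordinates ever reach this size along it.

*Step 2. The lengths of all closed geodesics of the surfaces $Y_t$ have a common positive lower bound.*

For each curve $\alpha$ the path $J(e^{-L_\alpha(Y_t)})$ has finite length. Since $J$ is complete, $e^{-L_\alpha(Y_t)}$ stays in a compact subset of $\Delta$. That is,
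$$\inf_t\lambda_\alpha(Y_t)>0.\tag{10.1}$$
By Step 1, the Bers decompositions of the surfaces $Y_t$ involve only finitely many curves. By (10.1) and (2.1), the lengths of these curves on $Y_t$ are bounded below. Every other curve crosses a curve of a Bers decomposition of $Y_t$, so its length is bounded below by the collar lemma. Since a shortest closed geodesic is simple, Step 2 follows.

*Step 3. The path stays in a compact set.*

Fix two pants decompositions that together fill $S$. By Step 2 and Mumford's compactness theorem [FM], the path lies over a compact subset of moduli space. So there is a $K$ such that, for each $t$, some $\mathrm{Mod}$-translate of this pair has all its lengths on $Y_t$ at most $K/2$. By (2.1) and Step 1, only finitely many translates occur. The set of points of $T$ at which a given filling system of curves has lengths at most $K/2$ is compact [K]. So the path lies in a finite union of compact sets.

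This proves the theorem for closed surfaces.

Now let $n\ge1$. Regard the punctures as cone points of order $4$. The resulting orbifold is hyperbolic, so by Selberg's lemma it is finitely covered by a closed surface of some genus $g'\ge2$. Lifting complex structures defines a holomorphic map $\iota\colon T_{g,n}\to T_{g',0}$.

The covering is ramified at every point over a puncture. So quadratic differentials with simple poles at the punctures lift to holomorphic ones, and Teichmüller maps lift to Teichmüller maps. Therefore $\iota$ preserves the Teichmüller distance. In particular it is a proper holomorphic embedding. Its composition with the map $F$ constructed for $T_{g',0}$ has the required properties. Theorem 1.1 is proved. ∎

## 11. Concluding remarks

The metric induced by $F$ has the potential $|F|^2$. So Theorem 1.1 also shows that $T_{g,n}$ carries a complete Kähler metric of nonpositive bisectional curvature with a bounded real analytic potential.

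In genus zero there is a much shorter argument, and it gives a target of finite dimension. Cross ratios embed the moduli space of spheres with $n$ labelled punctures as a closed submanifold of a product of thrice punctured spheres. This embedding lifts to an immersion of $T_{0,n}$ into a polydisc, which is complete for the Poincaré metric. Applying $J$ in each factor gives a complete bounded immersion into some $\mathbb C^N$, to which [BG] applies. The same holds for $T_{2,0}$, which is biholomorphic to $T_{0,6}$.

For higher genus, our bound on $\Phi$ uses the fact that different curves occupy orthogonal coordinates. We therefore leave open the finite dimensional form of Yang's problem for Teichmüller space.

**QUESTION 11.1.** *For $g\ge3$, does $T_{g,0}$ admit a complete bounded holomorphic immersion into $\mathbb C^N$ for some finite $N$?*
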